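\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\AA}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\VV}{\mathcal V}
\newcommand{\F}{\mathbf F}
\newcommand{\W}{\mathbf W}
\newcommand{\one}{\mathbf 1}
\newcommand{\ft}{\mathfrak t}
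\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sD}{\mathsf D}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Th}{\mathrm{Th}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{im}

\title[String topology operations and Reidemeister torsion]
{String topology operations under Chen's iterated integrals and Reidemeister torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Chen's iterated integrals with coefficients in flat bundles
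take the string bracket of a closed oriented manifold to the necklace
bracket, and the string cobracket to the necklace cobracket twisted by the
logarithm of a Reidemeister torsion. As applications, we determine the
string Lie bialgebra whenever the fundamental group is finite, and we show
that for trivial coefficients the twisting is an invariant of the oriented
homotopy type but not of the real homotopy type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Consider a closed connected oriented manifold $M$ of dimension $n\ge1$
with a basepoint $q_0$, and write $\Lambda$ for its space of smooth free
loops. The \emph{string bracket} $\mu^{S^1}$ and the \emph{string
cobracket} $\lambda^{S^1}$ of Chas and Sullivan~\cite{CS1,CS2} turn
$H_*^{S^1}(\Lambda,q_0)$ into an involutive Lie bialgebra.

Cieliebak and Volkov~\cite{CV} compare this structure with the algebraic
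one of~\cite{CFL}. Their Theorem~1.1 says that Chen's iterated integrals,
followed by homotopy transfer, take $\mu^{S^1}$ and $\lambda^{S^1}$ to
operations $\fp_{2,1,0}$ and $2\,\fp^\fm_{1,2,0}$ on the homology of the dual
cyclic bar complex of $H^*(M;\R)$. Their Corollary~1.2 says that for simply
connected $M$ this gives an isomorphism on reduced homology. Three
questions remain. First, the cobracket is twisted by a sum $\fm_{2,0}$ of
configuration space integrals, and one would like to know what this term
measures and whether it is needed. Second, the operations are not known to
preserve the reduced subcomplex, because no propagator is available which
is smooth on the blow-up of the diagonal and has square zero
(see~\cite[\S14.2]{CV}). Third, one would like an isomorphism without
assuming simple connectivity. In this paper we prove a version of the
theorem with local coefficients which addresses all three.

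To state it, let $E=(E_i)_{i\in I}$ be either the trivial line bundle, or a
finite nonempty family of pairwise non-isomorphic irreducible flat complex
vector bundles on $M$. Let $\BB$ be the space of cyclic words in letters dual to
$H^{>0}(M;\End E)$, modulo the class of the constant loop. A \emph{cyclic
Chen connection}, such as the one obtained from the Hodge propagator,
provides a differential on $\BB$ and a map
\[
  \F:H_*^{S^1}(\Lambda,q_0)\longrightarrow H(\BB).
\]
Poincar\'e duality gives $\BB$ the \emph{necklace bracket}
$\{\cdot,\cdot\}$ and the \emph{necklace cobracket} $\nu$. Finally, the
Reidemeister torsion of $M$, with coefficients in the universal deformation
of $\End E$, has a logarithm
\[
  \ft\in H^0(\BB)\otimes H^0(\BB).
\]
It is the log-determinant of a map between finite complexes, one of which
comes from a triangulation. The definitions are given
in~\S\S\ref{sec:alg}--\ref{sec:top}. Our main result is the following.

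\begin{theorem}\label{thm:main}
For all $M$ and $E$ as above and every cyclic Chen connection, the map $\F$
intertwines $\mu^{S^1}$ with $\{\cdot,\cdot\}$, and $\lambda^{S^1}$ with
\[
  \nu^\ft:=\nu+\{\cdot,\ft\}.
\]
If $H^1(M;\End E)=0$, then $\ft=0$.
\end{theorem}

The string topology operations depend on orientation conventions, through
signs determined by $n$ and the degrees of their arguments. We write
$\doteq$ for equality up to such a sign. The theorem is proved in this
sense, and we take the conventions to be those for which the signs are $+1$.
The relative sign of the two terms in $\nu^\ft$ is not subject to this ambiguity.

Local coefficients allow us to replace simple connectivity by finiteness of
the fundamental group, and this hypothesis cannot be weakened.

\begin{corollary}\label{cor:finite}
(a) Let $\pi_1(M)$ be finite, and let $E$ consist of all irreducible flat
complex bundles. Then $\F$ is surjective and there is an isomorphism of Lie
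bialgebras
\[
  H_*^{S^1}(\Lambda,q_0;\C)\cong
  \bigl(H(\BB),\{\cdot,\cdot\},\nu\bigr)\oplus Z,\qquad Z=\ker\F.
\]
Both operations vanish on $Z$. The space $Z$ has dimension $|I|-1$ in each
positive even degree and is zero in all other degrees.

(b) If $\pi_1(M)$ is infinite, then for no $E$ is $\F$ bijective in degree zero.
\end{corollary}

The second application concerns the dependence of $\ft$ on the manifold.
Suppose that $f:M\to M'$ is smooth of degree one, $E=f^*E'$, and $f$ induces
an isomorphism $H^*(M';\End E')\to H^*(M;\End E)$. Then a cyclic Chen
connection on $M'$ pulls back to one on $M$. The two manifolds share the
complex $\BB$ and the operations $\{\cdot,\cdot\}$ and $\nu$, and
$\F=\F'\circ f_*$.

\begin{theorem}\label{thm:inv}
(a) Let $f$ as above be a homotopy equivalence. If $E'$ is the trivial line
bundle, or if $f$ is simple, then $\ft=\ft'$.

(b) There exist such a map $f$ between $5$-manifolds, with trivial $E'$, and
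a class $w\in H_3^{S^1}(\Lambda,q_0)$ for which
\[
  \F^{\otimes2}\lambda^{S^1}(w)\neq\F'^{\otimes2}\lambda^{S^1}(f_*w).
\]
\end{theorem}

By (a), for trivial coefficients the twisted cobracket is an oriented
homotopy invariant, whatever the fundamental group. By (b) the twisting
cannot be omitted, nor can it be replaced by any expression in the cyclic
$A_\infty$-algebra $H^*(M;\R)$.

\begin{remark}
For the trivial line bundle, $\BB$ is the reduced dual cyclic bar complex.
Up to sign conventions, $\F$, $\{\cdot,\cdot\}$ and $\nu$ are then the maps
$\F$, $\fp_{2,1,0}$ and $2\,\fp_{1,2,0}$ of~\cite{CV}, formed with a
propagator of square zero. We can use such a propagator because we never
need its integral kernel. The homology of the dual cyclic bar complex is the
cyclic cohomology of the de Rham algebra for every propagator, so the two
theorems together show that $2\,\fp_{1,2,0}^\fm$ corresponds to $\nu^\ft$ on the
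image of $\F$. For simply connected $M$ we have $Z=0$, and
Corollary~\ref{cor:finite} becomes \cite[Corollary~1.2]{CV} with the
twisting removed. Our proofs do not use the results of~\cite{CV}.
\end{remark}

\begin{remark}
For simply connected $M$, an untwisted model is due to Naef and
Willwacher~\cite{NW}; see also~\cite{CEG}, and~\cite{CHV} for the chain level.
For general $M$ and trivial coefficients, the cobracket in~\cite{NW} is twisted by the one-loop
part of a partition function, and the authors point out that they know no
manifold for which this part is nontrivial. Naef~\cite{Naef} suggested that
it should compute an expansion of the Reidemeister torsion.
Theorem~\ref{thm:main} confirms this as far as the cobracket is concerned.
The effect of a homotopy equivalence on the loop coproduct is described by its
Whitehead torsion, see Naef and Safronov~\cite{NS} and Kenigsberg and
Porcelli~\cite{KP}; over $\Z$ the string cobracket is not homotopy
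invariant~\cite{Sumoto}. Our trace formula in~\S\ref{sec:trace} is a de Rham
counterpart of~\cite[Theorem~B]{NS}. Rivera and Takeda~\cite{RT} give a
different model for the loop coproduct of an arbitrary triangulated
manifold, in terms of simplicial chains.
\end{remark}

\begin{remark}
We borrow several ideas. The comparison of the string bracket with Wilson
loops of flat connections goes back to~\cite{CFP,AZ}. The description of a
cobracket as the divergence of a Hamiltonian derivation is due, for
surfaces, to Alekseev, Kawazumi, Kuno and Naef~\cite{AKKN}; see
also~\cite{ANPS}. Reidemeister torsion is treated as a volume form on a
derived moduli space in~\cite{NS2}.
\end{remark}

\begin{remark}
Like~\cite[Theorem~1.1]{CV}, Theorem~\ref{thm:main} is a statement on
homology. We do not construct an $\mathrm{IBL}_\infty$-morphism, and we do not
compare $\ft$ with $\fm_{2,0}$ away from the image of $\F$. We also do not
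know whether Theorem~\ref{thm:inv}(a) holds for all $f$ and $E'$.
\end{remark}

{\bf Structure of the paper. }
The argument has four parts.

\emph{I. Algebra (\S\S\ref{sec:alg}--\ref{sec:chen}). }
We introduce twisted complexes and their torsion, and define the necklace
operations and the class $\ft$.

\emph{II. Topology (\S\ref{sec:top}). }
Iterated integrals turn a cycle in $\Lambda$ into a derivation of a free
algebra, together with a lift of this derivation to the de Rham complex.

\emph{III. Analysis (\S\ref{sec:trace}). }
We define a regularized trace of such a lift, identify it with the
coproduct, and evaluate it by means of a handle decomposition.

\emph{IV. Proof (\S\ref{sec:proof}). }
We deduce a non-equivariant formula for the coproduct
(Theorem~\ref{thm:div}), and from it the three results above.

\section{Cyclic words and torsion}\label{sec:alg}

This section sets up the linear algebra. We work over $\K=\R$ or $\C$, with
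cohomological gradings and the Koszul sign rule. Commutators are graded, and
fibre integrals act from the left.

\subsection{The path algebra}

We fix flat bundles $E_i$, $i\in I$, of ranks $r_i$ such that
$H^0(M;\Hom(E_j,E_i))$ is $\K$ for $i=j$ and zero otherwise. Write
$E=\bigoplus E_i$ and
\[
  \AA=\bigoplus\AA_{ij},\qquad \AA_{ij}=\Om^*(M;\Hom(E_j,E_i)),\qquad
  H=\bigoplus H_{ij}=H(\AA).
\]
Choose a homogeneous basis $\{e_a\}$ of $H$ which is adapted to this
decomposition and contains the classes $\id_{E_i}$. Consider the quiver with
vertex set $I$ and, for each $e_a\in H_{ij}$, an arrow (or \emph{letter})
$\xi^a$ from $i$ to $j$ of degree $1-\deg e_a$. Let $T$ be its path algebra,
completed with respect to length. We denote by $\fm$ the ideal generated by
the letters and by $S$ the span of the trivial paths $1_i$. Tensor products
with $T$ are completed, and derivations are continuous and vanish on $S$.

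The letters $c_i$ dual to $\id_{E_i}$ have degree $1$, and we put
$c=\sum c_i$. The other letters have degree $\le0$ and generate a
subalgebra $\bar T\supset S$. For a $T$-bimodule $N$ let $|N|=N/[T,N]$. Thus
$|T|\supset|\bar T|$ are spaces of cyclic words, and we define
\[
  \one:=\sum r_i1_i,\qquad \BB:=|\bar T|/\K\one .
\]

\subsection{Twisted complexes}\label{ss:twisted}

For a graded vector space $V=\bigoplus V_{ij}$ and a $T$-bimodule $N$ put
$V[N]=\bigoplus V_{ij}\otimes1_iN1_j$. For example, $\AA[T]$ is an algebra
with a trace $\tr:\AA[T]\to\Om^*(M)\otimes|T|$.

An \emph{operator} $A:V\to V'$ is a formal sum
$\sum A_{s,t}\otimes(s,t)$ over pairs of paths. Here $s$ runs from $i$ to
$k$, $t$ runs from $l$ to $j$, and $A_{s,t}:V_{kl}\to V'_{ij}$ is linear. It
defines a map $V[N]\to V'[N]$ for each $N$, with $(s,t)$ multiplying by $s$
on the left and by $t$ on the right. The case $N=T\otimes T$ determines $A$.
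The terms with trivial $s$ and $t$ form the \emph{constant term} of $A$. For
finite dimensional $V=V'$ we have the supertrace
\[
  \Str A=\sum_{s,t\text{ closed}}\str(A_{s,t})\,|s|\otimes|t|\in|T|\otimes|T|,
\]
which vanishes on commutators. A derivation $X$ of $T$ acts on $T\otimes T$
and on operators, and $[X,A]=X(A)$.

Now let $\delta$ be a derivation of $T$ of degree $1$ with $\delta^2=0$ and
$\delta\fm\subset\fm^2$. A \emph{twisted complex} $(V,\p,a)$ is a complex
$(V,\p)=\bigoplus(V_{ij},\p)$ with an operator $a$ of degree $1$ without
constant term such that $D=\p+\delta+a$ has square zero. For an operator
between twisted complexes we put $\sD A=D'A-(-1)^{|A|}AD$. This is again an
operator, and $\Str\sD A=\delta\Str A$. A \emph{quasi-isomorphism} is a
$\sD$-closed operator of degree $0$ whose constant term is a
quasi-isomorphism. For elements of $|T|\otimes|T|$ we write $\equiv$ for
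equality modulo
\[
  \im\delta+\one\otimes|T|+|T|\otimes\one .
\]

{\bf Lifts. }
Let $X$ be a derivation of degree $0$ with $[\delta,X]=0$. A \emph{lift} of
$X$ to $(V,\p,a)$ is an operator $J$ of degree $0$ such that $X-J$ commutes
with $D$, that is,
\[
  \sD J=-X(a).
\]
A quasi-isomorphism $\psi:V\to V'$ is \emph{compatible} with lifts $J,J'$ if
the operator $(X-J')\psi-\psi(X-J)$ is $\sD$-exact. Compatibility is
preserved under composition.

A derivation of nonzero degree can be given degree $0$ by multiplying it with
a central parameter $\eps$ of the opposite degree, where $\eps^2=0$. We will
do so freely. Our formulas are linear in the derivation, so $\eps$ cancels
at the end.

\subsection{Torsion}\label{ss:torsion}

Let $\psi:V\to V'$ be a quasi-isomorphism of finite dimensional twisted
complexes. Its cone, in which $V$ is shifted by one, is a twisted complex
$(Z,\p,a)$ with $(Z,\p)$ acyclic. Choose a constant operator $h$ of degree
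$-1$ with $[\p,h]=1$ and $h^2=0$, and define
\begin{equation}\label{eq:torsion}
  \ft(\psi):=\Str\log g,\qquad g:=1+ha.
\end{equation}

\begin{lemma}\label{lem:torsion}
We have $(\p+\delta)g=gD$. If $\psi$ is compatible with lifts $J,J'$ of $X$,
then
\[
  \Str J'\equiv\Str J-X(\ft(\psi)).
\]
\end{lemma}

\begin{proof}
From $[\p+\delta,h]=1$ and $D^2=0$ we get
\[
  (\p+\delta)g=D-h(\p+\delta)a=D+haD=gD .
\]
The lifts $J,J'$ and a primitive from the definition of compatibility form
a triangular lift $J_Z$ to the cone, with $\Str J_Z=\Str J'-\Str J$. Now
\[
  g(X-J_Z)g^{-1}=X-A,\qquad A:=X(g)g^{-1}+gJ_Zg^{-1},
\]
commutes with $\p+\delta$, and so does $X$. Hence $A=[\p+\delta,hA]$, and
$\Str A=X(\ft(\psi))+\Str J_Z$ is $\delta$-exact.
\end{proof}

\section{Chen connections}\label{sec:chen}

In this section we recall Chen's formal connections~\cite{Chen}, with the
letters $c_i$ adjoined, and define the algebraic side of
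Theorem~\ref{thm:main}.

\subsection{Definition and existence}

Let $\om_1=\sum e_a\xi^a\in H[T]$. Let $\dot T$ be the free $T$-bimodule on
letters $\dot\xi^a$ of the same degrees as the $\xi^a$, and denote the
derivation $T\to\dot T$, $\xi^a\mapsto\dot\xi^a$, by a dot. Derivations of
$T$ are extended to $\dot T$ so as to commute with the dot.

\begin{definition}
A \emph{Chen connection} consists of a derivation $\delta$ as
in~\S\ref{ss:twisted} and an element $\om\in\AA[T]$ of degree $1$ such that
\[
  (d+\delta)\om+\om^2=0
\]
and the following conditions hold.
\begin{enumerate}[(i)]
\item $\delta c=-c^2$, and $\delta\xi=-[c,\xi]+\bar\delta\xi$ with
$\bar\delta\xi\in\bar T$ for the letters $\xi$ of $\bar T$.
\item $\om=c+\bar\om$, where $\bar\om\in\AA[\bar T]$ has no constant term and
the coefficient of each letter $\xi^a$ represents $e_a$.
\end{enumerate}
It is \emph{cyclic} if for every derivation $Y$ of $T$,
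\begin{equation}\label{eq:cyclic}
  \int_M\tr\bigl(Y(\om)\,\dot\om\bigr)
  =\sigma(Y):=\int_M\tr\bigl(Y(\om_1)\,\dot\om_1\bigr)\in|\dot T|.
\end{equation}
\end{definition}

By (i), $\delta=\bar\delta$ on $|\bar T|$. Thus $|\bar T|$ is a subcomplex of
$|T|$, and it is a retract by the map $c\mapsto0$.

\begin{lemma}\label{lem:exist}
Cyclic Chen connections exist.
\end{lemma}

\begin{proof}
Choose metrics on $M$ and the $E_i$. Let $\Pi$ be the harmonic projection
and $P=-d^*\Delta^{-1}$ the Hodge propagator on $\AA$, so that
$dP+Pd=\Pi-1$ and $P^2=P\Pi=\Pi P=0$. The Hodge star, combined with the
fibrewise adjoint, preserves harmonic forms and exchanges exact and coexact
forms. Therefore $\im P$ is orthogonal to $\im P\oplus\im\Pi$ for the pairing
$\int_M\tr(\alpha\beta)$. Identify $H$ with $\im\Pi$ and define $\om,\delta$
recursively by the homotopy transfer formulas
\[
  \om=\om_1+P(\om^2),\qquad \delta\om_1=-\Pi(\om^2).
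\]
The curvature $\kappa=(d+\delta)\om+\om^2$ satisfies
$\kappa=-P(d+\delta)(\om^2)=-P[\kappa,\om]$, so it vanishes by induction on
length. It follows that $\delta^2\om=0$, and applying $\Pi$ gives
$\delta^2=0$. The operator $P$ annihilates $c^2$, as well as $[c,u]$ for $u$
with values in $\im\Pi\oplus\im P$. This gives (i) and (ii) by induction.
Finally, \eqref{eq:cyclic} holds because $\om-\om_1$ has values in $\im P$.
\end{proof}

\subsection{Divergence and the necklace operations}\label{ss:necklace}

Fix a Chen connection. Then $(\AA,d,\ad_\om)$ is a twisted complex, and
$D\dot\om=0$. For $v\in V[T]$ there is a unique operator $\Jac(v):H\to V$
with
\[
  \dot v=\Jac(v)\,\dot\om_1 ,
\]
because an operator on $H$ is determined by its value on $\dot\om_1$. We define
\[
  \iota:=\Jac(\om),\qquad a_H:=-\Jac(\delta\om_1),\qquad
  J_Y:=\Jac(Y\om_1),\qquad \Div Y:=-\Str J_Y
\]
for a derivation $Y$ of $T$.

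\begin{lemma}\label{lem:jac}
(a) $(H,0,a_H)$ is a twisted complex and $\iota:H\to\AA$ is a
quasi-isomorphism. The map $Y\mapsto Y(\om)$ is a quasi-isomorphism
$(\Der T,[\delta,\cdot])\to(\AA[T],D)$.

(b) If $X$ has degree $0$ and $[\delta,X]=0$, then $J_X$ is a lift of $X$ to $H$.

(c) For each $\ft\in|\bar T|^{\otimes2}$ of degree $0$, the map
$Y\mapsto\Div Y+Y(\ft)$ is a chain map $\Der T\to(|T|/\K\one)^{\otimes2}$.
\end{lemma}

\begin{proof}
By definition, $D=\delta+a_H$ and $X-J_X$ both annihilate $\dot\om_1$, and
$D\iota\dot\om_1=D\dot\om=0$. So the operators $D^2$, $[D,X-J_X]$ and
$\sD\iota$ vanish. The constant term of $\iota$ is a quasi-isomorphism by
(ii). Filtering by length, we see that $\iota:H[T]\to\AA[T]$ is a
quasi-isomorphism, and $Y\mapsto Y(\om_1)$ identifies $\Der T$ with $H[T]$.
This proves (a) and (b).

For (c), the chain rule in degree $0$ reads
$J_{[Y,Y']}=Y(J_{Y'})-Y'(J_Y)+[J_{Y'},J_Y]$. Taking supertraces, we get
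\[
  \Div[\delta,Y]=\delta\Div Y-(-1)^{|Y|}\,Y(\Div\delta).
\]
By (i), $a_H$ is the sum of $\ad_c$ and an operator with coefficients in
$\bar T$. The latter has supertrace zero, since $\bar T$ has no elements of
positive degree. As $H_{ij}$ has Euler characteristic $r_ir_j\chi(M)$,
\[
  \Div\delta=\Str\ad_c=\chi(M)\sum_i r_i\,(c_i\otimes\one-\one\otimes c_i).
\]
Thus $Y(\Div\delta)$ vanishes in the quotient. Finally, $\delta\ft=0$ for
degree reasons.
\end{proof}

Suppose now that the connection is cyclic. The map $\sigma:\Der T\to|\dot T|$
is bijective by Poincar\'e duality. By~\eqref{eq:cyclic} and
Lemma~\ref{lem:jac}(a), it commutes with the differentials up to the sign
$(-1)^n$. For $\phi\in|\bar T|$ let $X_\phi:=\sigma^{-1}(\dot\phi)$ be its
\emph{Hamiltonian derivation}. It sends all letters into $\bar T$, so we can
define on $\BB$
\begin{equation}\label{eq:necklace}
  \{\phi,\phi'\}:=X_\phi(\phi'),\qquad \nu(\phi):=\Div X_\phi,\qquad
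  \nu^\ft(\phi):=\Div X_\phi+X_\phi(\ft).
\end{equation}
By Lemma~\ref{lem:jac}(c) these operations descend to cohomology, where
$\nu^\ft$ depends only on the class of $\ft$ in $H^0(\BB)^{\otimes2}$. The
bracket contracts a letter of $\phi$ with a letter of $\phi'$ by the inverse
of the Poincar\'e pairing, and $\nu$ contracts two letters of $\phi$. These
are the necklace operations of~\cite{BL,Ginzburg,Schedler}, in their graded
form~\cite{CFL}.

\subsection{The torsion class}\label{ss:class}

Let $T_0=H^0(\bar T)$. This is a quotient of $T$, and
$H^0(\BB)=|T_0|/\K\one$. The notions of~\S\ref{sec:alg} make sense over
$T_0$ with $\delta=0$. In this case $g$ in~\eqref{eq:torsion} is an
isomorphism from the cone to a constant complex. Hence $\ft(\psi)$ is, up to
an overall sign convention, the image of the Whitehead torsion of $\psi$
under the homomorphism
\begin{equation}\label{eq:logdet}
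  A\longmapsto\tr\log(\bar A^{-1}A)
\end{equation}
on invertible operators, where $\bar A$ is the constant term of $A$. In
particular, it depends only on the homotopy class of $\psi$ and is additive
under composition~\cite{MilnorW}.

The image $\om_0\in\AA^1[T_0]$ of $\om$ is a flat connection in the usual
sense. So $d+\ad_{\om_0}$ defines a local system $\VV$ on $M$ with fibres
$\End(E_x)[T_0\otimes T_0]$. After choosing a smooth triangulation and a
point in each simplex, the simplicial cochains $C^*(M;\VV)$ form a finite
dimensional twisted complex over $T_0$. Composing $\iota$ with integration
over simplices gives a quasi-isomorphism $\psi_0:H\to C^*(M;\VV)$.

\begin{definition}
The \emph{torsion class} is $\ft:=\ft(\psi_0)\in H^0(\BB)\otimes H^0(\BB)$.
We use the same letter for a representative in $|\bar T|^{\otimes2}$.
\end{definition}

Moving a chosen point along a path changes the identification of the fibre
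by a constant operator and by $\Ad_U$, for some $U$ with constant term $1$.
We have
\begin{equation}\label{eq:Ad}
  \Str\log\Ad_U=\tr\log U\otimes\one-\one\otimes\tr\log U\equiv0 .
\end{equation}
So $\ft$ does not depend on the points, and it does not depend on the
triangulation because torsion is invariant under subdivision. If $H^1=0$,
then $T_0=S$ and $\ft=0$.

{\bf Gauge transformations. }
Let $g\in\AA[\bar T]$ have degree $0$ and constant term $1$. Then
$\om^g=g\om g^{-1}-\bigl((d+\delta)g\bigr)g^{-1}$ is a Chen connection with
the same $\delta$. For every derivation $Y$ of degree $0$ commuting with $\delta$,
including the dot,
\begin{equation}\label{eq:gauge}
  Y(\om^g)=g\,Y(\om)\,g^{-1}-D^g\bigl(Y(g)g^{-1}\bigr).
\end{equation}
Hence the operator $\iota$ of $\om^g$ is homotopic to $\Ad_g\circ\iota$.
By~\eqref{eq:Ad}, the torsion class is unchanged.

\section{Iterated integrals and string topology}\label{sec:top}

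Here we define the map $\F$ and express the string topology operations
through it. We fix a Chen connection, which need not be cyclic.

\subsection{Chen's transport}

Let $\gamma:B\times[0,1]\to M$ be a smooth family of piecewise smooth paths,
with evaluation maps $\ev_s$. Trivialize $\gamma^*E$ in the direction of
$s\in[0,1]$ by the flat connection, write
$\gamma^*\om=ds\wedge A_s+\om_s$, and solve
\[
  \p_sU_{0s}=U_{0s}A_s,\qquad U_{00}=1 .
\]
The \emph{transport} $U=U_{01}$ is the generating series of Chen's iterated
integrals of $\om$. It is a form on $B$ of total degree $0$ with values in
$\Hom(\ev_1^*E,\ev_0^*E)[\bar T]$; the letters $c_i$ do not occur because
their coefficients are functions. The following properties are standard
consequences of the differential equation, see~\cite{Chen}.
\begin{enumerate}[(U1)]
\item $U$ is multiplicative under concatenation and invariant under
reparametrization, also in families. It equals $1$ on constant paths, and
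reversing a path inverts it.
\item $DU:=(d+\delta)U+(\ev_0^*\om)U-U(\ev_1^*\om)=0$.
\item $\dot U=\int_0^1U_{0s}\,(\ev_s^*\dot\om)\,U_{s1}$.
\item The transport of $\om^g$ is $(\ev_0^*g)\,U\,(\ev_1^*g)^{-1}$.
\end{enumerate}

\begin{lemma}\label{lem:gauge}
Given finitely many disjoint closed coordinate balls in $M$, there is a
gauge transformation after which $\bar\om$ vanishes on all of them.
\end{lemma}

\begin{proof}
On a slightly larger ball, trivialize $E$ by the flat connection and let $g$
be the transport along the rays from the centre. By (U2), $\om^g=c$. Now cut
off $\log g$.
\end{proof}

For a family of loops put $W:=\tr U$. By (U1), (U2) and (U4), this form is
$(d+\delta)$-closed, gauge invariant, and unchanged under rotation of the
loops by an amount depending on the parameter. So it defines a cocycle on the
Borel space of $\Lambda$. On cycles of dimension $k$ we define
\[
  \W:H_*(\Lambda)\to H(|\bar T|),\qquad \F:H_*^{S^1}(\Lambda)\to H(|\bar T|)
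\]
by $(-1)^{k(k-1)/2}\int W$. With this sign, $\W\otimes\W$ is given by the same
rule applied to the form $W\otimes W$ on $\Lambda\times\Lambda$. On the space
$\Lambda_0$ of constant loops we have $W=\one$. We therefore obtain maps from
$H_*(\Lambda,\Lambda_0)$ and $H^{S^1}_*(\Lambda,q_0)$ to $H(\BB)$, which we
denote by the same letters.

Let $\EE:H_*(\Lambda)\to H_*^{S^1}(\Lambda)$ and
$\MM:H_*^{S^1}(\Lambda)\to H_{*+1}(\Lambda)$ be the erase and mark maps of the
Gysin sequence. Then $\W=\F\EE$. By Thom's theorem, it suffices to consider
classes represented by closed oriented manifolds. An equivariant cycle $w$ is
then a circle bundle over such a manifold with an equivariant map to
$\Lambda$, and $\MM w$ is its total space. The transport of a rotated loop is
$U_{s1}U_{0s}$, so (U3) gives
\begin{equation}\label{eq:mark}
  \dot\phi\doteq\int_{\MM w}\tr(U\,\ev_0^*\dot\om)
  \qquad\text{for }\phi=\int_wW .
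\end{equation}

\subsection{String topology operations}\label{ss:ops}

The loop product $\mu(z_1,z_2)$ is represented by the concatenated loops over
the fibre product of $z_1$ and $z_2$ along $\ev_0$. For the Goresky--Hingston
coproduct $\bar\lambda:H_*(\Lambda)\to H_*(\Lambda,\Lambda_0)^{\otimes2}$ we
use the definition by a Thom class~\cite{GH,HW}; for transverse cycles it
amounts to cutting the loops at their self-intersections. Let $\Th(x,y)$ be a closed
$n$-form on $M\times M$, supported near the diagonal, with $\int_y\Th=1$. Then
\begin{equation}\label{eq:coproduct}
  (\W\otimes\W)\bar\lambda(z)\doteq\int_z\int_0^1\Th(\gamma(s),\gamma(0))\,
  W(\gamma|_{[0,s]}\cdot\eta)\otimes W(\eta^{-1}\cdot\gamma|_{[s,1]}),
\end{equation}
where $\eta$ is the short geodesic from $\gamma(s)$ to $\gamma(0)$.

The equivariant operations are $\mu^{S^1}=\EE\mu(\MM\otimes\MM)$ and
$\lambda^{S^1}=(\EE\otimes\EE)\lambda\MM$. Here $\lambda$ is any of the
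extensions of $\bar\lambda$ to reduced loop homology considered
in~\cite[\S4.2]{CV}. Since $\W$ factors through $H_*(\Lambda,\Lambda_0)$,
\begin{equation}\label{eq:equiv}
  \F\mu^{S^1}=\W\mu(\MM\otimes\MM),\qquad
  \F^{\otimes2}\lambda^{S^1}=(\W\otimes\W)\bar\lambda\MM .
\end{equation}

\subsection{The derivation associated to a cycle}\label{ss:derivation}

Let $z:B\to\Lambda$ be a cycle of dimension $k$. We first make $\ev_0$ a
submersion. Choose diffeomorphisms $g_v$ of $M$, with $v$ in an even
dimensional ball $O$, such that $g_0=\id$ and $v\mapsto g_v(x)$ is a
submersion for each $x$. Replace $z$ by the family $g_v\circ z$ over
$B\times O$, and let $\int_z$ stand for $\int_{B\times O}\rho\wedge(\cdot)$,
where $\rho$ is a compactly supported top form on $O$ of integral $1$. This
does not change the class of the integral of a closed form. It applies equally
to equivariant cycles. We now have a fibre integration $\ev_*$, characterized
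by $\int_M\ev_*(u)\,\alpha=\int_zu\,\ev_0^*\alpha$, and we define
\[
  \beta_z:=\ev_*U\in\AA[\bar T].
\]
This form has degree $n-k$, and $D\beta_z=0$ by (U2). By
Lemma~\ref{lem:jac}(a), there exist a derivation $X$ of $T$ and
$\kappa\in\AA[T]$ with
\begin{equation}\label{eq:assoc}
  [\delta,X]=0,\qquad X(\om)=\beta_z+D\kappa .
\end{equation}
We call such an $X$ \emph{associated to $z$}. By (U4) and~\eqref{eq:gauge},
this property is preserved under gauge transformations. We multiply $\ev_*$,
$\beta_z$, $X$ and $\kappa$ by a parameter $\eps$ so that $X$ has degree $0$.

\begin{proposition}\label{prop:bracket}
If $X$ is associated to $z$, then for every equivariant cycle $w$,
\[
  \W\mu(z,\MM w)\doteq X(\F w)\qquad\text{in }H(|T|).
\]
\end{proposition}

\begin{proof}
Modulo $\delta$-exact terms we compute
\[
  X(\F w)\stackrel{(1)}{\doteq}\int_{\MM w}\tr\bigl(U\,\ev_0^*X(\om)\bigr)
  \stackrel{(2)}{=}\int_{\MM w}\tr(U\,\ev_0^*\beta_z)
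  \stackrel{(3)}{\doteq}\W\mu(z,\MM w).
\]
Step (1) is~\eqref{eq:mark} with $X(\xi^a)$ substituted for $\dot\xi^a$.
Step (2) uses~\eqref{eq:assoc}, (U2) and Stokes' theorem. Step (3) uses base
change for fibre integrals and (U1).
\end{proof}

Next we define an operator $\JJ$ on $\AA$, the linearization of $\beta_z$ with
respect to the connection:
\[
  \JJ u:=\ev_*\int_0^1U_{0s}\,(\ev_s^*u)\,U_{s1}.
\]
Its coefficients are continuous in the $C^\infty$-topology.

\begin{lemma}\label{lem:lift}
The operator $\JJ-\ad_\kappa$ is a lift of $X$ to $\AA$, and $\iota$ is
compatible with the lifts $J_X$ and $\JJ-\ad_\kappa$.
\end{lemma}

\begin{proof}
Apply (U2) and Stokes' theorem on $[0,1]$. As $\ev_*$ now has degree $1$, we get
\[
  D\JJ u-\JJ Du=-\ev_*\bigl(U\,\ev_0^*u-\ev_0^*u\,U\bigr)=-[\beta_z,u].
\]
Hence $\sD(\JJ-\ad_\kappa)=-\ad_{\beta_z+D\kappa}=-X(\ad_\om)$. Next, (U3)
gives $\dot\beta_z=\JJ\dot\om$. Applying the dot to~\eqref{eq:assoc} therefore
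yields $X\dot\om=(\JJ-\ad_\kappa)\dot\om+D\dot\kappa$. Since $X-J_X$ and $D$
annihilate $\dot\om_1$, this says that
\[
  (X-\JJ+\ad_\kappa)\,\iota-\iota\,(X-J_X)=\sD\Jac(\kappa).\qedhere
\]
\end{proof}

\section{A trace formula}\label{sec:trace}

The lift $\JJ$ is not of trace class. In this section we compose it with a
smoothing operator $K$ homotopic to the identity and compute the supertrace
of $\JJ K$ in two ways.

If $Au(x)=\int_yk(x,y)u(y)$ has a smooth kernel, then $\Str A$ is the integral
over the diagonal of the fibrewise trace of $k$. The fibrewise trace of
$u\mapsto UuU'$ is $\tr U\otimes\tr U'$. This definition agrees with the usual
supertrace on operators of finite rank, and $\Str\sD A=\delta\Str A$ by Stokes'
theorem. If $A'$ has continuous coefficients, then $A'A$ has a smooth kernel
as well.

\subsection{The smoothing operator}\label{ss:K}

Choose a Morse function whose critical points $x_1,\dots,x_l$ have increasing
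critical values and nondecreasing indices, and a metric which is Euclidean in
Morse charts. Let $\Phi_t$ be the negative gradient flow, and let $B_j$ be
disjoint coordinate balls around the $x_j$. \emph{In this section we assume
that $\bar\om=0$ on the $B_j$.}

The proof of~\cite[Theorem~3.2]{MilnorM} provides compact domains with smooth
boundary
\[
  \emptyset=M_0\subset M_1\subset\dots\subset M_{2l}=M .
\]
Here $M_{2j-2}$ is a sublevel set just below $x_j$, and $M_{2j-1}$ is the
corresponding sublevel set of Milnor's modified function. They have the
following properties.
\begin{enumerate}[(H1)]
\item The closure of $M_{2j-1}\setminus M_{2j-2}$ lies in the interior of
$B_j$, and $M_{2j-1}$ deformation retracts onto the union of $M_{2j-2}$ and the
descending disc of $x_j$.
\item The inclusion $M_{2j-1}\subset M_{2j}$ is a homotopy equivalence.
\item The flow enters each $M_\ell$ transversely, and for some $\tau>0$ we have
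$\Phi_\tau(M_{2j})\subset\operatorname{int}M_{2j-1}$ for all $j$.
\end{enumerate}
To see (H3), recall that in a Morse chart the modified function is, up to a
constant, $-|u|^2+|v|^2-m(|u|^2+2|v|^2)$ with $-1<m'\le0$. It therefore
decreases strictly along nonconstant flow lines.

Let $\Th$ be supported within distance $R$ of the diagonal. For
$0\le t\le\tau$ and $y$ within distance $R$ of $\Phi_t(x)$, let $\eta^t_{x,y}$ be the
path which follows the flow from $x$ to $\Phi_t(x)$ and then the short
geodesic to $y$. We choose $R$ so small that the following holds.
\begin{enumerate}[(K1)]
\item A path $\eta^\tau_{x,y}$ which starts in $M_\ell$ stays in $M_\ell$. If it
starts in $M_{2j}$, then it ends in $M_{2j-1}$.
\item An initial segment of $\eta^\tau_{x,y}$ with both ends in
$M_{2j-1}\setminus M_{2j-2}$ lies in $B_j$.
\item Each loop $\eta^t_{x,x}$ lies in a convex ball around $x$. For $t=\tau$
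this ball is contained in some $B_j$.
\end{enumerate}
This is possible by compactness. Indeed, as $R\to0$ the paths converge to flow
segments, which satisfy (H3) and are constant when closed.

Writing $\eta=\eta^\tau_{x,y}$ and $U$ for the transport along $\eta$, we define
\begin{align*}
  Ku(x)&:=\int_y\Th(\Phi_\tau(x),y)\;U\,u(y)\,U^{-1},\\
  Gu(x)&:=\int_y\Th(\Phi_\tau(x),y)\int_0^1U_{0s}\,(\ev_s^*u)\,U_{0s}^{-1}.
\end{align*}
The operator $K$ has a smooth kernel. By (U2) and Stokes' theorem,
\[
  \sD K=0,\qquad \sD G=K-1 .
\]

\subsection{The trace and the coproduct}

\begin{proposition}\label{prop:geom}
In the setting of~\S\ref{ss:derivation}, we have $\Str(\ad_\kappa K)\equiv0$,
and $\Str(\JJ K)$ represents $(\W\otimes\W)\bar\lambda(z)$ up to a sign
depending only on $n$ and $\dim z$.
\end{proposition}

\begin{proof}
By (K3), the transport along $\eta^\tau_{x,x}$ equals $1$. So the fibrewise
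trace of $\ad_\kappa K$ is a multiple of
$\tr\kappa\otimes\one-\one\otimes\tr\kappa$, which proves the first claim.

For $0\le t\le\tau$ put $\eta=\eta^t_{\gamma(s),\gamma(0)}$ and
\[
  \Theta_t:=\int_z\int_0^1\Th\bigl(\Phi_t(\gamma(s)),\gamma(0)\bigr)\,
  W(\gamma|_{[0,s]}\cdot\eta)\otimes W(\eta^{-1}\cdot\gamma|_{[s,1]}).
\]
Then $\Theta_0$ is the right hand side of~\eqref{eq:coproduct}. The kernel of
$\JJ K$ is obtained by applying $\JJ$ to the first variable of the kernel of $K$.
Restricting it to the diagonal sets $y=\gamma(0)$, so by (U1) we get
$\Str(\JJ K)\doteq\Theta_\tau$.

The integrand is a $(d+\delta)$-closed form on $z\times[0,1]\times[0,\tau]$.
By Stokes' theorem, $\Theta_\tau-\Theta_0$ is $\delta$-exact up to the
contributions of the faces $s=0$ and $s=1$. On the face $s=0$, the first loop
is $\eta^t_{x,x}$ with $x=\gamma(0)$. By (K3) we can contract it to $x$ along
geodesics, and integrating $W$ over this contraction gives
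\[
  W(\eta^t_{x,x})=\one+(d+\delta)\zeta .
\]
The form $\zeta$ vanishes for $t=0$, where the loop is constant, and for
$t=\tau$, where the contraction takes place in some $B_j$. Applying Stokes'
theorem once more, we see that the contribution of this face is $\equiv0$.
The face $s=1$ is treated in the same way, using the second loop.
\end{proof}

\subsection{The trace and the Morse complex}\label{ss:morse}

We filter $\AA$ by the subcomplexes of forms vanishing on $M_\ell$. The graded
piece $\GG_\ell$ consists of the forms on $M_\ell$ which vanish on
$M_{\ell-1}$. By (H1) and (H2), $\GG_{2j}$ is acyclic and the cohomology of
$\GG_{2j-1}$ is $\End(E_{x_j})$, placed in the degree of the index of $x_j$.
Let $C$ be the direct sum of these spaces, with the corresponding filtration.

Restriction of forms to $M_\ell$ has a continuous linear section~\cite{Seeley}.
The de Rham complex of each $M_\ell$ is continuously homotopy equivalent to its
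cohomology by Hodge theory, and hence so is each $\GG_\ell$. Choose continuous
contractions of the $\GG_\ell$ onto their cohomology. Identify $\AA$ with
$\bigoplus\GG_\ell$ by means of the sections, and apply the perturbation
lemma~\cite{Crainic} to the off-diagonal part of $d$. We obtain a differential
$\p$ on $C$, chain maps $p:\AA\to C$ and $q:C\to\AA$, and a homotopy $P$. They
are filtered and continuous, respect the indices $i,j\in I$, and satisfy
\[
  pq=1,\qquad qp-1=[d,P],\qquad pP=0,\qquad Pq=0,\qquad P^2=0 .
\]
A second application of the perturbation lemma, to $a=\ad_\om$, gives filtered
operators
\[
  p_a=p(1-aP)^{-1},\quad q_a=(1-Pa)^{-1}q,\quad P_a=(1-Pa)^{-1}P,\quad
  a_C=p\,a\,q_a .
\]
Here $(C,\p,a_C)$ is a twisted complex, $p_a$ and $q_a$ are quasi-isomorphisms,
and
\[
  p_aq_a=1,\qquad q_ap_a-1=\sD P_a,\qquad p_aP_a=0 .
\]
The summand $\ad_c$ of $a$ commutes with $p$, $q$ and $P$. Because
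$pP$, $Pq$ and $P^2$ vanish, it drops out of $p_a,q_a,P_a$ and contributes just
$\ad_c$ to $a_C$.

\begin{lemma}\label{lem:morse}
The element $\ft(p_a\iota)$ lies in $|\bar T|^{\otimes2}$ and represents the
torsion class $\ft$.
\end{lemma}

\begin{proof}
The operators $\iota$ and $p_a$ do not involve $c$. Hence the twisting operator
of the cone of $p_a\iota$ is the sum of $\ad_c$ and an operator with
coefficients in $\bar T$. Expand the logarithm in~\eqref{eq:torsion}. We have
$h\ad_ch=0$, and $\Str(h\ad_c)=0$ because $h$ has degree $-1$. By cyclicity of
the supertrace, all terms containing $\ad_c$ vanish. This proves the first claim.

The class of $\ft(p_a\iota)$ can now be computed over $T_0$. There $p_a$ is a
filtered quasi-isomorphism from the de Rham complex of $\VV$ to $C$. Since
$\bar\om=0$ on $B_j$, it induces the standard identification of
$H^*(M_{2j-1},M_{2j-2};\VV)$ with the fibre $\VV_{x_j}$. As the critical points are
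ordered by index, $C$ is therefore the cellular cochain complex of the handle
decomposition, with its natural basis. This complex is simple homotopy
equivalent to that of a smooth triangulation~\cite[\S9]{MilnorW}.
By~\eqref{eq:Ad}, the two torsions agree in $H^0(\BB)^{\otimes2}$.
\end{proof}

\begin{proposition}\label{prop:trace}
Let $X$ be a derivation of degree $0$ with $[\delta,X]=0$, and let $J$ be a
lift of $X$ to $\AA$ with continuous coefficients. Then
\[
  J_C:=p_aJq_a-p_aX(q_a)
\]
is a lift of $X$ to $C$, the map $p_a$ is compatible with $J$ and $J_C$, and
\[
  \Str(JK)\equiv\Str J_C .
\]
\end{proposition}

\begin{proof}
Put $L=X-J$. Then $X-J_C=p_aLq_a$ commutes with $D$, and
\[
  (X-J_C)p_a-p_aL=p_aL\,\sD P_a=\sD(p_aLP_a).
\]
Here $p_aLP_a$ is an operator because $p_aP_a=0$. This proves the first two
claims. For the last one we compute
\begin{align*}
  \Str(JK)&\stackrel{(1)}{=}\Str(Jq_ap_aK)-\Str\bigl(J(\sD P_a)K\bigr)\\
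  &\stackrel{(2)}{\equiv}\Str(p_aKJq_a)-\Str\bigl(X(a)P_aK\bigr)\\
  &\stackrel{(3)}{\equiv}\Str(p_aJq_a)-\Str\bigl(p_aG\,X(a)\,q_a\bigr)
     -\Str\bigl(X(a)P_aK\bigr).
\end{align*}
In (1) we insert $1=q_ap_a-\sD P_a$. In (2) we use cyclicity for operators of
finite rank, and we apply $\Str\sD=\delta\Str$ to $JP_aK$, recalling that
$\sD J=-X(a)$. In (3) we insert $K=1+\sD G$ and argue likewise with $p_aGJq_a$.
It remains to show that the three operators
\[
  p_aX(q_a),\qquad p_aG\,X(a)\,q_a,\qquad X(a)P_aK
\]
have supertrace zero.

By (K1), $K$ and $G$ are filtered, hence so are these three operators. The
supertrace of a filtered operator on $C$ depends only on its graded pieces. The
same is true of a filtered operator on $\AA$ with smooth kernel, because the
kernel on $(\operatorname{int}M_\ell\setminus M_{\ell-1})^2$ is determined by
the induced operator on $\GG_\ell$.

For even $\ell$, the graded piece of $C$ is zero, and $K$ induces zero on
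$\GG_\ell$ by (K1). So there is no contribution.

Let $\ell=2j-1$. On $\GG_\ell$ we have $a=\ad_c$ by (H1). Hence $p_a,q_a,P_a$
induce the same constant operators as $p,q,P$, and $X(q_a)$ induces zero. The
operator $X(a)$ induces $\ad_{X(c)}$, which preserves the degree of forms. By
(K2), $K$ and $G$ induce constant operators, of degrees $0$ and $-1$. Thus
$p_aG\,X(a)\,q_a$ and $X(a)P_aK$ induce operators which lower the degree in $C$,
respectively the degree of forms, by one. These have supertrace zero.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We now assemble the pieces, and then derive Corollary~\ref{cor:finite} and
Theorem~\ref{thm:inv}.

\subsection{The main theorem}

The following non-equivariant statement is the core of
Theorem~\ref{thm:main}. It says that the coproduct is the divergence with
respect to the volume form given by Reidemeister torsion.

\begin{theorem}\label{thm:div}
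Consider any Chen connection, a cycle $z$ in $\Lambda$, and a derivation $X$
associated to $z$. Then
\[
  (\W\otimes\W)\bar\lambda(z)\doteq\Div X+X(\ft)
  \qquad\text{in }H\bigl((|T|/\K\one)^{\otimes2}\bigr).
\]
\end{theorem}

\begin{proof}
The statement is gauge invariant. By Lemma~\ref{lem:gauge} we may therefore
assume that $\bar\om=0$ on the balls $B_j$. Let $J=\JJ-\ad_\kappa$ be the lift from
Lemma~\ref{lem:lift}. Then in cohomology
\[
  (\W\otimes\W)\bar\lambda(z)\stackrel{(1)}{\doteq}\Str(JK)
  \stackrel{(2)}{=}\Str J_C
  \stackrel{(3)}{=}\Str J_X-X(\ft)=-\bigl(\Div X+X(\ft)\bigr).
\]
Here (1) is Proposition~\ref{prop:geom} and (2) is Proposition~\ref{prop:trace}.
For (3), note that $p_a\iota$ is compatible with $J_X$ and $J_C$ by
Lemma~\ref{lem:lift} and Proposition~\ref{prop:trace}, and apply
Lemmas~\ref{lem:torsion} and~\ref{lem:morse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
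Let $w$ be an equivariant cycle, $\phi=\int_wW$, and $X$ a derivation
associated to $\MM w$. Modulo $\delta$-exact terms in $|\dot T|$,
\[
  \sigma(X)\stackrel{(1)}{=}\int_M\tr\bigl(X(\om)\,\dot\om\bigr)
  \stackrel{(2)}{=}\int_M\tr(\beta_{\MM w}\,\dot\om)
  \stackrel{(3)}{\doteq}\dot\phi=\sigma(X_\phi).
\]
Step (1) is cyclicity, step (2) uses~\eqref{eq:assoc} and $D\dot\om=0$, and step
(3) is~\eqref{eq:mark}. Since $\sigma$ is an isomorphism of complexes up to sign,
$X_\phi\doteq X+[\delta,Y]$ for some $Y$. Now $[\delta,Y](\om)=D(Y(\om))$, so
$\pm X_\phi$ is itself associated to $\MM w$. Proposition~\ref{prop:bracket},
Theorem~\ref{thm:div} and~\eqref{eq:equiv} yield
\begin{equation}\label{eq:final}
  \F\mu^{S^1}(w,w')\doteq X_\phi(\F w'),\qquad
  \F^{\otimes2}\lambda^{S^1}(w)\doteq\Div X_\phi+X_\phi(\ft).
\end{equation}
All terms have coefficients in $\bar T$. Applying the retraction $c\mapsto0$, we
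see that the first equation holds in $H(|\bar T|)$ and the second one in
$H(\BB\otimes\BB)$. In view of~\eqref{eq:necklace}, this is the assertion. The
vanishing of $\ft$ for $H^1=0$ was noted in~\S\ref{ss:class}.
\end{proof}

\subsection{The case of a finite fundamental group}

\begin{proof}[Proof of Corollary~\ref{cor:finite}(a)]
Here $H^1=0$. So $\ft=0$, and $\bar T$ is finite dimensional in each degree. We
denote graded duals by ${}^\vee$ and let $c$ act by zero on $\bar T$ and
$\bar T^\vee$.

{\bf Step 1. }
\emph{For $x_0,x\in M$, integration of $U$ is an isomorphism from the homology of
the space of paths from $x_0$ to $x$ to the cohomology of
$\Hom(E_x,E_{x_0})[\bar T]$.}

Fix $x_0$. For an open set $O\subset M$ let $\FF(O)$ be the complex of forms on
$O$ with values in the graded dual of $\Hom(E_x,E_{x_0})[\bar T]$, twisted by
$\om$. By (U2), pairing with $U$ is a chain map from $\FF(O)$ to the smooth
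singular cochains of the space of paths from $x_0$ to $O$. Let $\KK(O)$ be its
cone. If $O$ is a ball, then both complexes restrict quasi-isomorphically to a
fibre. So the cohomology of $\KK$ forms local systems $\KK^q$, which vanish for
$q<-1$. We must show that they all vanish.

Tensor both complexes with $E_l^*$, for $l\in I$, and take $O=M$. The path space is
contractible, so its cohomology is $E^*_{l,x_0}$ in degree $0$. The other complex is
\[
  \bigoplus_iE^*_{i,x_0}\otimes\AA[N_i],\qquad N_i=(1_i\bar T)^\vee ,
\]
where $T$ acts on $N_i$ from the right through the projection onto $\C1_l$. By means of
$\iota$ we replace $\AA[N_i]$ with $H[N_i]$. The latter is dual to the complex spanned by the
elements $s\dot c_l$ and $s\dot\xi$, where $s$ is a path in $\bar T$ starting at $i$ and
$\xi$ is a letter of $\bar T$ ending at $l$. By condition (i) for a Chen connection, this
is the cone of the map $s\dot\xi\mapsto\pm s\xi\,\dot c_l$. That map is injective, with
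cokernel $\C$ for $i=l$ and zero otherwise. So we again get $E^*_{l,x_0}$ in degree $0$.
Evaluating on the constant path shows that the chain map induces the identity.

Hence the Mayer--Vietoris spectral sequence with second page
$H^*(M;\KK^*\otimes E_l^*)$ converges to zero for each $l$. If $q$ is minimal with
$\KK^q\ne0$, it follows that $H^0(M;\KK^q\otimes E_l^*)=0$ for all $l$. This is impossible,
since a nonzero representation of a finite group contains an irreducible one.

{\bf Step 2. }
Let $\QQ=|\bar T\dot c|\oplus|\dot{\bar T}|$ be the quotient of $|\dot T|$ obtained by
setting $c=0$. \emph{Integration of the closed form $\widehat W=\tr(U\,\ev_0^*\dot\om)$ is an
isomorphism $H_*(\Lambda)\to H(\QQ)$.}

The dual map is the composition of the quasi-isomorphism
$\iota:\QQ^\vee=H[\bar T^\vee]\to\AA[\bar T^\vee]$ with the map
$u\mapsto\tr(U\,\ev_0^*u)$ to cochains on $\Lambda$. The second map is defined over each
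open subset of $M$, and over a ball it is a quasi-isomorphism by Step~1 with $x=x_0$. The
claim follows by Mayer--Vietoris.

{\bf Step 3. }
Call a sequence of complexes $A\to A'\to A''$ \emph{admissible} if its composition is zero,
the first map is injective, the second is surjective, and the quotient of kernel by image in
the middle is acyclic. It then has a natural long exact cohomology sequence.

Let $\CC=|\bar T|/S$ and $\QQ'=\QQ/S\dot c$, and consider
\begin{equation}\label{eq:connes}
  \CC\xrightarrow{\ \mathsf B\ }\QQ'\xrightarrow{\ \mathsf I\ }\CC,\qquad
  \mathsf B\phi=\dot\phi,\quad \mathsf I|s\dot c|=|s|,\quad \mathsf I\bigl(|\dot{\bar T}|\bigr)=0 .
\end{equation}
In each length, both summands of $\QQ'$ are copies of the space of closed paths. If $t$ is
the cyclic rotation, then $\mathsf B$ is the norm map, $\mathsf I$ is the projection to
coinvariants, and the component $|\dot{\bar T}|\to|\bar T\dot c|$ of the differential is
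$\pm(1-t)$. So~\eqref{eq:connes} is admissible.

Let $\pi:\widetilde Y\to Y$ be the circle bundle over the Borel space of $\Lambda$, with Euler
class $e$. Let $\Om(Y)$ be the complex of compatible families of smooth forms on the smooth
simplices of $Y$, and let $\Om(\widetilde Y)$ be the analogous complex for the circle bundles over
these simplices. Then
\[
  \Om(Y)\xrightarrow{\ \pi^*\ }\Om(\widetilde Y)\xrightarrow{\ \pi_*\ }\Om(Y)
\]
is admissible, and its long exact sequence is the Gysin sequence. Up to sign we have
$\mathsf I\widehat W=\pi^*W$ and, by (U3), $\pi_*\widehat W=\mathsf BW$. So $W$ and $\widehat W$
define a map from the dual of~\eqref{eq:connes} to this sequence.

By Step~2, the cone of the middle map has cohomology $H^0(\Lambda)$, concentrated in degree $0$.
Let $\CC'$ be the cone of $\CC^\vee\to\Om(Y)$, which lives in degrees $\ge0$. The long exact
sequence of the cones shows that $H^0(\CC')=H^0(\Lambda)$, and that the connecting map
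$H^{k-2}(\CC')\to H^k(\CC')$ is an isomorphism for $k\ge1$. By naturality, the subspace
$H^0(\Lambda)[e]\subset H^*(Y)$ maps isomorphically onto $H^*(\CC')$. Therefore
\[
  H^*(Y)=H(\CC^\vee)\oplus H^0(\Lambda)[e].
\]
In degree $0$, the map $\F:H_0(\Lambda)\to S$ is given by the character table and is bijective.
Dualizing and dividing by $H_*^{S^1}(q_0)$, we obtain an isomorphism
\begin{equation}\label{eq:split}
  \bigl(\F,(\cap\,e^k)_{k\ge1}\bigr):H_*^{S^1}(\Lambda,q_0)\xrightarrow{\ \cong\ }
  H(\BB)\oplus\bigoplus_{k\ge1}H_0(\Lambda,q_0),
\end{equation}
where the $k$-th summand sits in degree $2k$. This gives the statements about $\F$ and the
dimension of $Z$.

{\bf Step 4. }
By~\eqref{eq:mark} and Step~2, the mark map vanishes on $Z$. Hence so do both operations. The
image of $\EE$ is annihilated by $\cap\,e$, so it lies in the first summand of~\eqref{eq:split}.
Thus both operations take values in the first summand, and \eqref{eq:split} is a direct sum of Lie
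bialgebras. Theorem~\ref{thm:main} identifies the operations on the first summand.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}(b)]
Suppose that $\F$ is bijective in degree zero. The source has the nontrivial conjugacy classes of
$\pi_1(M)$ as a basis, so its dimension is at most countable. The target $|T_0|/\K\one$ is an inverse
limit of finite dimensional spaces, so its dimension is finite or uncountable. Hence $\pi_1(M)$ has
finitely many conjugacy classes, and the target equals $|T_0/\fm^m|/\K\one$ for some $m$.

Transport defines a homomorphism from $\pi_1(M)$ to the units of the finite dimensional algebra
$\End(E_{q_0})[T_0/\fm^m]$. It is injective, since $\F$ vanishes on each element of its kernel.
So $\pi_1(M)$ is a finitely generated linear group, and it is residually finite by Malcev's theorem.
Its finite quotients have boundedly many conjugacy classes, hence bounded order by Landau's theorem.
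Therefore $\pi_1(M)$ is finite.
\end{proof}

\subsection{Homotopy invariance}

Let $f:M\to M'$ be as in the Introduction. Since $f$ has degree one, the pullback $f^*\om'$ of a
cyclic Chen connection satisfies~\eqref{eq:cyclic} with the same $\sigma$. Moreover, $\iota=f^*\iota'$.
Additivity of torsion gives
\begin{equation}\label{eq:diff}
  \ft-\ft'=\ft(f^*),\qquad f^*:C^*(M';\VV')\to C^*(M;f^*\VV').
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:inv}(a)]
Up to sign, the right hand side of~\eqref{eq:diff} is obtained by applying the monodromy of $\VV'$ and
then~\eqref{eq:logdet} to a matrix representing the Whitehead torsion of $f$. Elementary matrices
contribute zero, and so do the units $\pm\gamma$, $\gamma\in\pi_1(M')$, by~\eqref{eq:Ad}. This settles
the case that $f$ is simple.

Let $E'$ be the trivial line bundle. Modulo $\fm^m$, the monodromy factors through the image $\Gamma$
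of $\pi_1(M')$ in the group $1+\fm/\fm^m\subset T_0/\fm^m$. The group $\Gamma$ is finitely generated,
torsion-free and nilpotent, so its Whitehead group vanishes by the theorem of Farrell and
Hsiang~\cite{FH}. Hence $\ft-\ft'$ vanishes modulo $\fm^m$ for every $m$.
\end{proof}

\subsection{An example}

\begin{proof}[Proof of Theorem~\ref{thm:inv}(b)]
Let $N$ be the mapping torus of the involution $-1$ of $\R^2/\Z^2$, and let $N'\cong S^1\times S^2$ be
the mapping torus of the half turn of $S^2$. Collapsing the complement of a disc around the origin gives
an equivariant map $\R^2/\Z^2\to S^2$ of degree one. It induces a map
\[
  f:M=N\times S^2\longrightarrow M'=N'\times S^2
\]
of degree one. This is an isomorphism on real cohomology, because the involution acts by $-1$ on
$H^1(\R^2/\Z^2)$.

Take the Chen connection from Lemma~\ref{lem:exist} on $M'$ and pull it back to $M$. There is one letter
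$\xi$ of degree zero, dual to a $1$-form $\theta$ which we normalize to have period $1$ over the base
circle. As $\theta\wedge\theta=0$, we have $\om_0=\theta\xi$ and $T_0=\R[[\xi]]$. With $t=e^\xi$, a loop
of period $k$ has $\F=t^k$. Put $t_1=t\otimes1$ and $t_2=1\otimes t$.

{\bf The torsion. }
The monodromy of $\VV$ around the base circle is $u=(t_1/t_2)^{\pm1}$. The cellular complex of either
mapping torus is the cone of $1-u\,j^*$ on the cochains of the fibre, where $j$ is the involution. The two
fibres differ by the two-dimensional space $H^1(\R^2/\Z^2)$, on which $1-u\,j^*$ is multiplication by
$1+u$. Taking the product with $S^2$ multiplies the logarithm of the torsion by $\chi(S^2)=2$.
So~\eqref{eq:diff} gives
\[
  \ft-\ft'\equiv\pm4\log\frac{1+t_1/t_2}{2}.
\]

{\bf The class $w$. }
The suspension flow on $N$ closes up after two turns and defines an action of $S^1=\R/\Z$ whose orbits
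have period $2$. Choose a map $b:S^1\times S^1\to S^2$ of degree one. Let $w\in H_3^{S^1}(\Lambda)$ be the
class of the family of loops
\[
  s\longmapsto\bigl(s\cdot x,\;b(y,s)\bigr),\qquad (x,y)\in(\R^2/\Z^2)\times S^1 ,
\]
where $x$ runs through a fibre of $N$. The product of the normalized area forms of the fibre and of $S^2$ is
a closed $4$-form on $M$. Up to sign, it is Poincar\'e dual to a loop $\gamma$ of period $1$, and its integral over
$\ev_0(\MM w)$ is $\pm1$. So $\ev_0(\MM w)$ has intersection number $\pm1$ with $\gamma$, and
$\F\mu^{S^1}(w,\gamma)=\pm t^3$. The derivation $X=X_{\F w}$ has degree $0$. By the first equation
in~\eqref{eq:final} it satisfies $X(t)=\pm t^3$, that is,
\[
  X(\xi)=\pm t^2 .
\]

Since $\F w=\F'f_*w$, the untwisted terms in Theorem~\ref{thm:main} agree for the two manifolds. We conclude that
\begin{align*}
  \F^{\otimes2}\lambda^{S^1}(w)-\F'^{\otimes2}\lambda^{S^1}(f_*w)
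  &\doteq X(\ft-\ft')=\pm4\,\frac{t_1}{t_1+t_2}\,(t_1^2-t_2^2)\\
  &=\pm4\,(t_1^2-t_1t_2)\equiv\mp4\,t\otimes t .
\end{align*}
This is nonzero in $(\R[[\xi]]/\R)^{\otimes2}$.
\end{proof}

\end{document}
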